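\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title{A short proof of effective ampleness for cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14M10. Secondary: 14F10}
\keywords{Complete intersections, ample cotangent bundle}

\begin{abstract}
We give a short, self-contained proof of the Coskun--Riedl degree bounds for ampleness of the cotangent bundle of a general complete intersection of dimension $n$ and codimension $c \geq 2n-2$, with better constants. A variant of the proof shows that degrees at least $40n^2$ suffice in every codimension $c \geq n$.
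\end{abstract}

\maketitle

\section{Introduction}
Let $X \subset \PP^N$ be cut out by $c$ general complex hypersurfaces of degrees $d_1, \dots, d_c$, and assume that $n = N-c \geq 2$. We show by a direct argument that, for an integer $a \geq -1$, the bundle $\Omega_X(-a)$ is ample whenever $c \geq 2n-2$ and
$$d_i > \frac{(2n-2)(4n-5)(a+4)}{N-3n+3} + 2 \quad \mbox{for all } i.$$
This contains both parts of the main theorem of Coskun and Riedl \cite{CR}; see Corollary \ref{cor-CR}.

The ampleness of $\Omega_X$ for $c \geq n$ and large degrees was predicted by Debarre \cite{Debarre}. Brotbek settled the case of surfaces \cite{BrotbekCot} and the case of equal degrees with $c \geq 3n-2$ \cite{BrotbekExp}. The full conjecture is a theorem of Xie \cite{Xie} and of Brotbek and Darondeau \cite{BD}. The explicit bounds in this generality, due to Xie and to Deng \cite{Deng}, grow faster than exponentially in $N$. For $c \geq 2n-2$, Coskun and Riedl found a bound quadratic in $n$. Their proof has four inputs: a computation of Segre classes, Brotbek's theorem on base loci \cite{BrotbekCot}, Darondeau's global generation theorem for slanted vector fields \cite{Darondeau}, and the Grassmannian technique of Riedl and Yang \cite{RY}.

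We keep their plan, which is to obtain positivity away from codimension $2$ in a larger dimension and then pass to linear sections, but we use none of these four inputs. Apart from basic facts, the only result we quote is Siu's criterion for bigness. Three observations make this possible. First, Siu's inequality can be checked term by term, without evaluating Segre classes. Second, a symmetric differential only has to be differentiated along the fibers of $\PP\Omega_X \to X$, so the one-line identity (\ref{eq-key}) can take the place of global generation. Third, a bad locus whose codimension does not grow under slicing has a component that is invariant under all translations, which is absurd.

These arguments still work when the larger complete intersection is singular in a controlled way. As a result, $\Omega_X$ is ample for every $c \geq n$ once all $d_i \geq 40n^2$. We know of no earlier polynomial bound for $n \leq c < 2n-2$.

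\subsection*{Organization of the paper} In \S \ref{sec-codim2}, we construct one symmetric differential on a universal family and bound the degrees of curves on which it is nonzero. In \S \ref{sec-main}, we take linear sections and finish the proof. The extension to $c \geq n$, which is not needed for the theorem of Coskun and Riedl, is in \S \ref{sec-small}.

\section{Positivity away from codimension $2$}\label{sec-codim2}
For a smooth variety $X \subset \PP^j$, we view $\PP\Omega_X$ as the space of pairs $(p,\ell)$, where $\ell$ is a line tangent to $X$ at $p$. Let $\zeta$ be the tautological class and $H$ the hyperplane class, so that sections of $k\zeta - bH$ are sections of $(\Sym^k \Omega_X)(-b)$. Since $\Omega_{\PP^j}(2)$ is globally generated, $L = \zeta + 2H$ is nef and $L+H$ is ample.

Fix $n \geq 2$ and degrees $d_1, \dots, d_c \geq 3$, and set
$$N = n+c, \qquad m = 2n-2, \qquad M = m+c = N+n-2, \qquad e = \min_i d_i - 2.$$
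Let $B_j$ be the vector space of tuples $F = (F_1, \dots, F_c)$ of forms of these degrees in $x_0, \dots, x_j$, and let
$$\uU_j = \{ (F,p) \in B_j \times \PP^j : F(p) = 0\}.$$
This is a vector bundle over $\PP^j$, on which $G_j = \GL_{j+1}$ acts by $g(F,p) = (F \circ g^{-1}, gp)$. Let $\uU^\circ \subset \uU_M$ be the open set where $dF(p)$ has rank $c$. Its complement has codimension $M-c+1 \geq 2$. Let $\Omega$ be the relative cotangent bundle of $\uU^\circ \to B_M$, and let $\pi : Y = \PP\Omega \to \uU^\circ$ be the projection. The points of $Y$ are triples $(F,p,\ell)$.

We will produce a symmetric differential from Siu's criterion.

\begin{theorem}\cite[Theorem 2.2.15]{Lazarsfeld}\label{thm-Siu}
Let $D$ and $D'$ be nef $\mathbb{Q}$-divisors on a projective variety of dimension $w$. Then $D - D'$ is big provided that $D^w > w\, D^{w-1} \cdot D'$.
\end{theorem}

\begin{lemma}\label{lem-big}
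Let $h, D, D_1, \dots, D_s$ be nef divisors on a smooth projective variety $Q$. Assume that each $D - D_i$ is nef and that $h^{r+1} = 0$, where $1 \leq r \leq s$. Let $W \subset Q$ be a subvariety of dimension $w \geq 1$ and class $\prod_{i=1}^s (D_i + e_i h)$, with all $e_i \geq e$ and $D^w \cdot W > 0$. Then $D - \tau h$ is big on $W$ for every rational $\tau$ with
$$0 \leq \tau < \frac{e(s-r+1)}{rw}.$$
\end{lemma}
\begin{proof}
For $I \subset \{1, \dots, s\}$, put $\beta_I = D^{w-1} \prod_{i \in I} (e_i h) \prod_{i \notin I} D_i$, and let $\beta_j = \sum_{|I| = j} \beta_I$. Intersection numbers of nef divisors are nonnegative, so for $i \notin I$ we have
$$D \cdot \beta_{I \cup \{i\}} \geq D_i \cdot \beta_{I \cup \{i\}} \geq e\, h \cdot \beta_I.$$
Summing over the pairs $(I,i)$ with $|I| = j-1$ gives $j\, D \cdot \beta_j \geq e(s-j+1)\, h \cdot \beta_{j-1}$. Since $h \cdot \beta_j = 0$ for $j \geq r$,
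$$D^w \cdot W \geq \sum_{j=1}^r D \cdot \beta_j \geq \frac{e(s-r+1)}{r} \sum_{j=0}^{r-1} h \cdot \beta_j = \frac{e(s-r+1)}{r}\, D^{w-1} \cdot h \cdot W.$$
The left side is positive, so Theorem \ref{thm-Siu} applies with $D' = \tau h$.
\end{proof}

The next proof ends by dividing out divisorial zeros, an idea of Diverio and Trapani \cite{DT}.

\begin{proposition}\label{prop-form}
Assume that $c \geq m$, and let $t$ be a rational number with
$$0 \leq t+2 < \frac{e(c-m+1)}{m(2m-1)}.$$
Then there are integers $k > 0$ and $b \geq tk$ and a section $\omega$ of $(\Sym^k \Omega)(-b)$ on $\uU^\circ$ whose zero set has codimension at least $2$.
\end{proposition}
\begin{proof}
The geometric generic fiber $X' \subset \PP^M$ of $\uU^\circ \to B_M$ is a smooth complete intersection of dimension $m$, over a field isomorphic to $\CC$. In $Q = \PP(\Omega_{\PP^M}|_{X'})$, the subbundle $W = \PP\Omega_{X'}$ is cut out by the $dF_i$, so its class is $\prod_{i=1}^c (L + (d_i-2)H)$. On $Q$ we have $H^{m+1} = 0$ and, since $c \geq m$, also $L^{2m-1} \cdot W \geq H^m \cdot L^{M-1} > 0$. By Lemma \ref{lem-big} with $D = D_i = L$ and $h = H$, the class $\zeta - tH$ is big on $W$.

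Taking sections commutes with field extension. Hence, for some $k>0$, the bundle $(\Sym^k \Omega)(-tk)$ has a nonzero rational section on $\uU^\circ$ that is regular on the generic fiber. Let $\Delta$ be its divisor of zeros and poles. Since $\uU^\circ$ is open in a vector bundle over $\PP^M$, we have $\Delta \sim qH$ for an integer $q$. Moreover, $q \geq 0$ because $\Delta$ is effective on $X'$. Dividing by a rational section of $\OO(q)$ with divisor $\Delta$ gives $\omega$, with $b = tk+q$.
\end{proof}

We now differentiate $\omega$, following the method of slanted vector fields of Voisin \cite{Voisin} and Siu \cite{Siu}. The fields of type (ii) below are the standard ones \cite{Paun, Merker}; see also \cite{CHLX} for a recent use of their analogues on $2$-jets. Taking the first nonvanishing derivative is a familiar device, used for instance in \cite{EKL}.

\begin{proposition}\label{prop-curve}
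Let $\omega$ be a section of $(\Sym^k \Omega)(-b)$ on $\uU^\circ$ with $k>0$, and let $C \subset Y$ be a complete integral curve. If $\omega$ is nonzero at some point of $\pi(C)$, then
$$\zeta \cdot C \geq \left(\frac{b}{k} - 2\right) H \cdot C.$$
\end{proposition}
\begin{proof}
Let $\fF \subset T_Y$ be the $\OO_Y$-submodule generated by
\begin{enumerate}
\item[(i)] the vector fields of the action of $G_M$, and
\item[(ii)] the local fields that fix $(p,\ell)$ and move $F$ in the direction of a tuple vanishing to order at least $2$ at $p$.
\end{enumerate}
The fields (ii) are tangent to $Y$ because they change neither $F(p)$ nor $dF(p)$. They form a subbundle, which is spanned by the fields that move a single $F_i$ in a direction
\begin{equation}\label{eq-fields}
(p_\alpha x_\beta - p_\beta x_\alpha)(p_\gamma x_\delta - p_\delta x_\gamma)\, R(x), \qquad \deg R = d_i - 2.
\end{equation}
These expressions are quadratic in $p$, and the fields (i) are global. Hence $\fF(2)$ is globally generated.

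We claim that $\fF$ contains every local field tangent to the fibers of $\pi$. Locally on $Y$, represent $p$ by a vector, choose a second vector $\xi$ such that $p$ and $\xi$ span $\ell$, and choose a linear form $\lambda$ with $\lambda(p) = 0$ and $\lambda(\xi) = 1$, all depending regularly on the point of $Y$. A field tangent to the fibers has the form $(\dot F, \dot p, \dot \xi) = (0,0,v)$ with $(\partial_v F)(p) = 0$. Write
\begin{equation}\label{eq-key}
(0,0,v) = (-\lambda\, \partial_v F,\ 0,\ v) + (\lambda\, \partial_v F,\ 0,\ 0).
\end{equation}
The first summand is the infinitesimal action of the matrix $x \mapsto \lambda(x) v$, so it is an $\OO_Y$-linear combination of the fields (i). The second is of type (ii), since both $\lambda$ and $\partial_v F$ vanish at $p$. This proves the claim.

View $\omega$ as a section of $\aA = \OO_Y(k\zeta - bH)$. On some fiber of $\pi$ meeting $C$ it is a nonzero form of degree $k$, so it vanishes to order at most $k$ at each point of that fiber. By the claim, there are local sections $\theta_1, \dots, \theta_\mu$ of $\fF$, with $0 \leq \mu \leq k$, such that the derivative $\theta_1 \cdots \theta_\mu\, \omega$, computed in a local trivialization of $\aA$, is not identically zero on $C$. Take $\mu$ minimal. All derivatives along $\fF$ of lower order vanish on $C$. By the Leibniz rule, $(\theta_1 \cdots \theta_\mu\, \omega)|_C$ is therefore $\OO_Y$-linear in each $\theta_i$ and, as a local section of $\aA|_C$, independent of the trivialization. We obtain a nonzero map $\fF^{\otimes \mu} \to \aA|_C$. Since $\fF(2)$ is globally generated, $\aA(2\mu)|_C$ has a nonzero section. Thus $k\, \zeta \cdot C \geq (b - 2\mu) H \cdot C \geq (b-2k) H \cdot C$.
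\end{proof}

\section{Positivity along every curve}\label{sec-main}
It remains to move every curve off the zero set of $\omega$. Regard $\PP^j$ as the hyperplane $x_{j+1} = 0$ in $\PP^{j+1}$. An \emph{extension} of $(F,p) \in \uU_j$ is a pair $(\widetilde F, p)$, where $\widetilde F$ is a tuple in more variables that restricts to $F$. The following lemma is a version of the principle of Riedl and Yang \cite[Theorem 2.3]{RY}, with a different proof. The empty set has infinite codimension.

\begin{lemma}\label{lem-slice}
Let $Z \subset \uU_{j+1}$ be a closed $G_{j+1}$-invariant subset of codimension at least $r \geq 1$. Let $Z' \subset \uU_j$ be the set of pairs all of whose extensions to $\PP^{j+1}$ lie in $Z$. Then $Z'$ is closed, $G_j$-invariant and of codimension at least $r+1$.
\end{lemma}
\begin{proof}
The set $Z'$ is the intersection over all tuples $R$ of the closed sets $\{(F,p) : (F + x_{j+1}R, p) \in Z\}$, and it is invariant because $G_j \subset G_{j+1}$. By homogeneity, we may compute codimensions in the vector spaces $A_j \subset \uU_j$ and $A_{j+1} \subset \uU_{j+1}$ lying over $p = (1:0:\dots:0)$.

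Suppose that $Z' \cap A_j$ has a component of codimension at most $r$. Its preimage $T$ under the restriction map $A_{j+1} \to A_j$ is irreducible, has codimension at most $r$ and lies in $Z$. So $T$ is a component of $Z \cap A_{j+1}$. Hence $T$ is preserved by the connected groups of substitutions $x_{j+1} \mapsto x_{j+1} + \tau x_i$, $\tau \in \CC$, for $1 \leq i \leq j$. By construction, $T$ is invariant under translation by every tuple $x_{j+1} R$. It is therefore invariant under translation by every tuple $(x_{j+1} + x_i) R$ as well. Together these tuples span $A_{j+1}$. Thus $T = A_{j+1}$, which contradicts $r \geq 1$.
\end{proof}

\begin{theorem}\label{thm-main}
Let $n \geq 2$, $c \geq 2n-2$ and $a \geq -1$ be integers, and let $N = n+c$. If
$$d_i > \frac{(2n-2)(4n-5)(a+4)}{N-3n+3} + 2$$
for all $i$, then $\Omega_X(-a)$ is ample for the general complete intersection $X \subset \PP^N$ of type $d_1, \dots, d_c$.
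\end{theorem}
\begin{proof}
The hypothesis says that $a+4 < \frac{e(c-m+1)}{m(2m-1)}$. So Proposition \ref{prop-form} provides a section $\omega$ for some $t > a+2$. Let $Z_M \subset \uU_M$ be the set of points whose $G_M$-orbit misses the open set $\{\omega \neq 0\} \subset \uU^\circ$. It is closed, invariant and of codimension at least $2$. Applying Lemma \ref{lem-slice} a total of $M - N = n-2$ times, we see that the set $Z_N \subset \uU_N$ of pairs all of whose extensions to $\PP^M$ lie in $Z_M$ has codimension at least $n$. Since $\dim \uU_N = \dim B_N + n$, a general $F \in B_N$ defines a smooth $X$ with only finitely many points $p$ such that $(F,p) \in Z_N$.

We claim that $\zeta - (t-2)H$ is nef on $\PP\Omega_X$. It is positive on curves in the fibers over $X$. Any other integral curve $C \subset \PP\Omega_X$ has a point lying over some $p$ with $(F,p) \notin Z_N$. Choose an extension $(\widetilde F, p)$ and $g \in G_M$ such that $\omega$ is nonzero at $g(\widetilde F, p)$. Along $X$, the differential $d\widetilde F$ has rank $c$ and kills $T_X$. Hence $(p',\ell) \mapsto g(\widetilde F, p', \ell)$ embeds $\PP\Omega_X$ in $Y$, compatibly with $\zeta$ and $H$. Proposition \ref{prop-curve}, applied to the image of $C$, gives $\zeta \cdot C \geq (t-2) H \cdot C$, as claimed.

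Since $-3 < a < t-2$, the class $\zeta - aH$ is a positive combination of this nef class and the ample class $\zeta + 3H$. It is therefore ample.
\end{proof}

\begin{corollary}[Coskun--Riedl {\cite[Theorem 3.2]{CR}}]\label{cor-CR}
For $n \geq 2$, the general $n$-dimensional complete intersection $X \subset \PP^N$ of type $d_1, \dots, d_c$ has the following properties.
\begin{enumerate}
\item A positive multiple of $\zeta - aH$ is globally generated on $\PP\Omega_X$, so that its stable base locus is empty, when $c \geq 2n-1$, $a \geq -1$ and every
$$d_i \geq \frac{(8n^2-10n+3)a + 40n^2-46n+13}{N-3n+2} + 2.$$
\item The bundle $\Omega_X$ is ample when $c \geq 2n-2$ and every
$$d_i \geq \frac{(2n-2)(24n-28)}{N-3n+3} + 2.$$
\end{enumerate}
\end{corollary}
\begin{proof}
The numerator in (1) equals $(2n-1)(4n-3)(a+5) + 4n-2$. This exceeds the numerator in Theorem \ref{thm-main}, while the denominator is smaller and positive. So $\zeta - aH$ is even ample. For (2), take $a = 0$ and note that $24n-28 > 4(4n-5)$.
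\end{proof}

Theorem \ref{thm-main} also shows that degrees $d_i \geq 3$ suffice for the ampleness of $\Omega_X$ when $N \geq 32n^2 - 69n + 38$. The corresponding threshold in \cite{CR} is $48n^2-101n+53$.

\section{Smaller codimension}\label{sec-small}
The assumption $c \geq 2n-2$ was needed only to construct $\omega$. We can weaken it by letting the new variables enter the equations linearly. They then play a role similar to that of the moving coefficients in \cite{BD, Xie}.

\begin{theorem}\label{thm-all}
Let $c \geq n \geq 2$ and $a \geq -1$ be integers, and let $N = n+c$. If
$$d_i > \frac{N(4n-5)(a+5)}{N-2n+1} + 2$$
for all $i$, then $\Omega_X(-a)$ is ample for the general complete intersection $X \subset \PP^N$ of type $d_1, \dots, d_c$.
\end{theorem}
\begin{proof}
Theorem \ref{thm-main} covers $n=2$, so assume that $n \geq 3$. Write $x = (x', y)$, where $x' = (x_0, \dots, x_N)$, and let $\Lambda = \{x' = 0\} \subset \PP^M$, a linear space of dimension $n-3$. For $N \leq j \leq M$, we change the notation as follows: $B_j$ consists of the tuples of degree at most $1$ in $y$, the bundle $\uU_j$ is taken over $\PP^j \setminus \Lambda$, and $G_j$ is the stabilizer of $\Lambda \cap \PP^j$. This group preserves $B_j$ and is transitive on $\PP^j \setminus \Lambda$. Nothing changes for $j=N$. The differential $dF(p)$ is still arbitrary, so the complement of $\uU^\circ$ still has codimension $M-c+1$.

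\smallskip
\noindent\emph{Step 1: construction of $\omega$.}
Let $\widetilde\PP \subset \PP^M \times \PP^N$ be the blowup of $\PP^M$ along $\Lambda$, let $h$ be the hyperplane class of $\PP^N$, and let $E \sim H-h$ be the exceptional divisor. On $\widetilde\PP$ we have $x' = \varepsilon z$, where $\varepsilon$ is the equation of $E$ and $z$ denotes the coordinates on $\PP^N$. Let $Q = \widetilde\PP \times_{\PP^M} \PP\Omega_{\PP^M}$, which has dimension $2M-1$.

Let $F$ be the geometric generic point of $B_M$, and write $F_i = f_i(x') + \sum_\nu y_\nu g_{i\nu}(x')$. Then
$$F_i / \varepsilon^{d_i-1} = \varepsilon f_i(z) + \sum_\nu y_\nu g_{i\nu}(z)$$
is the generic form of bidegree $(1, d_i-1)$ restricted to $\widetilde\PP$. By Bertini's theorem, these $c$ forms define a smooth irreducible variety $\widetilde X$ of dimension $m$. The geometric generic fiber of $\uU^\circ \to B_M$ is $X' = \widetilde X \setminus E$. On $Q|_{\widetilde X}$, the quotients $dF_i/\varepsilon^{d_i-2}$ are regular sections of $L + (d_i-2)h$. Let $W$ be their common zero scheme. It equals $\PP\Omega_{X'}$ away from $E$, and all its components have dimension at least $2M-1-2c = 2m-1$.

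At a point of $Q|_E$ with coordinates $(y,z)$ and direction $\xi = (\xi', \eta)$, the $2c$ equations of $W$ read
$$\sum_\nu y_\nu\, g_{i\nu}(z) = 0, \qquad \sum_\nu y_\nu\, (\partial_{\xi'} g_{i\nu})(z) = 0, \qquad 1 \leq i \leq c.$$
They impose $2c$ independent linear conditions on $B_M$ unless $\xi' \in \CC z$. On the locus $\xi' \in \CC z$, which has codimension $N \geq c$ in $Q|_E$, they impose $c$ conditions. So $W \cap Q|_E$ has dimension at most $\dim Q|_E - 2c = 2m-2$. It follows that $W$, as a cycle, is the closure of $\PP\Omega_{X'}$, and that its class is
$$\prod_{i=1}^c \big(H + (d_i-1)h\big)\big(L + (d_i-2)h\big).$$

The class $D = L+H$ is ample on $\PP\Omega_{\PP^M}$, and $W$ maps birationally onto its image there, so $D^{2m-1} \cdot W > 0$. Apply Lemma \ref{lem-big} with $s = 2c$, $r = N$ and $w = 4n-5$. Since $2c-N+1 = N-2n+1$, our hypothesis shows that $D - (t+3)h$ is big on $W$ for some rational $t > a+2$. Away from $E$, this class equals $\zeta - tH$. The second paragraph of the proof of Proposition \ref{prop-form} now yields $\omega$, with $b \geq tk$ and zero set of codimension at least $2$. The inequality $q \geq 0$ used there still holds: as $\dim \Lambda \leq m-2$, a general linear section of $X'$ of dimension $1$ is complete, and it is not contained in $\Delta$.

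\smallskip
\noindent\emph{Step 2: differentiation.}
Let $Y' \subset Y$ be the $G_M$-invariant open set where $\ell \cap \Lambda = \emptyset$. We check that Proposition \ref{prop-curve} holds for curves $C \subset Y'$. In (\ref{eq-fields}), take $\alpha, \beta \leq N$ and $R \in \CC[x']$. These directions lie in $B_M$ and span its tuples that vanish to order at least $2$ at $p$, as one sees on monomials after moving $p$ to $(1:0:\dots:0)$. On $Y'$ we may choose $\lambda \in \CC[x']$. Then $x \mapsto \lambda(x)v$ is in the Lie algebra of $G_M$ and $\lambda\, \partial_v F \in B_M$, so both summands in (\ref{eq-key}) lie in $\fF$. The rest of that proof is unchanged.

\smallskip
\noindent\emph{Step 3: slicing.}
Lemma \ref{lem-slice} holds for $N \leq j < M$ with the same proof, where $R$ now runs over tuples of forms in $x'$. Indeed, the substitutions $x_{j+1} \mapsto x_{j+1} + \tau x_i$ belong to $G_{j+1}$, and the tuples $x_i R$ with $1 \leq i \leq j+1$ span $A_{j+1}$. Finally, lines in $\PP^N$ miss $\Lambda$, so the embeddings of $\PP\Omega_X$ used in the proof of Theorem \ref{thm-main} land in $Y'$. With $\omega$ from Step 1, that proof shows that $\zeta - (t-2)H$ is nef and that $\zeta - aH$ is ample.
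\end{proof}

Since $N/(N-2n+1) \leq 2n$ for $N \geq 2n$, the case $a=0$ gives a quadratic bound in the whole range of Debarre's conjecture.

\begin{corollary}
If $c \geq n \geq 2$, then $c$ general hypersurfaces in $\PP^{n+c}$ of degrees at least $40n^2$ intersect in a variety with ample cotangent bundle.
\end{corollary}

\end{document}
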